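\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\re}{\noindent{\bf Remark}. }
\newcommand{\res}{\noindent{\bf Remarks}. }
\newcommand{\qd}{\hfill$\square$\bigskip}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\Up}{\Upsilon}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cS}{{\cal S}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}

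\title{Trace class amplitudes and sewing for Liouville theory\\ at strong and complex coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Liouville conformal field theory in every genus, in the sense of Segal, for every central charge $c\in\bbC\setminus(-\infty,1]$. Each surface of negative Euler characteristic is assigned a trace class operator between tensor powers of one Hilbert space. The operators are holomorphic in $c$, and sewing of surfaces becomes composition. For real $c>1$ the theory is unitary. This covers the strong coupling range $1<c<25$, which the probabilistic construction does not reach. The main tool is a quantitative irreducibility theorem for Fock representations of the Virasoro algebra, uniform in the momentum.
\end{abstract}

\section{Introduction}

Segal's axioms \cite{Seg04} require a conformal field theory to attach a Hilbert space to the circle and a trace class operator to a Riemann surface with boundary, so that sewing corresponds to composition. Dimock \cite{Dim07} studied this problem for bosons on the sphere. For a field of large mass he obtained trace class amplitudes. For the exponential fields of the massless theory he obtained only bilinear forms, because an estimate in all the boundary states at once was missing. Versions of the axioms have since been proved for $P(\phi)_2$ \cite{Pic08}, and in genus zero for the vacuum sector of any conformal net \cite{HT26}. For an interacting conformal boson the main result is that of Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV21}, who treat Liouville theory in all genera. The corresponding modular functor is constructed in \cite{BGKRX26}.

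Liouville theory has central charge $c=1+6Q^2$. The results just quoted rest on a functional integral and require $Q>2$, that is $c>25$. But the DOZZ structure constants \cite{DO94}, \cite{ZZ96} make sense whenever $\RE Q>0$, that is for all $c\in\bbC\setminus(-\infty,1]$. They have long been expected to define a conformal field theory in this whole region, unitary for $c>1$ \cite{Tes01}, \cite{RS15}. In the bootstrap literature consistency on all surfaces is deduced from identities for crossing kernels (see \cite{CER26}), with convergence taken as given. Convergence of conformal blocks at complex $c$ has been studied through Nekrasov's formula \cite{FM17}, \cite{ABT22}, \cite{LeF26}, for fixed momenta and genus at most one.

Here we prove that the theory exists in the whole region and in every genus. The amplitudes are trace class, they satisfy the sewing axiom, and they are unitary for $c>1$. The problem is formulated in section \ref{problem} and the results are theorems \ref{pants}, \ref{surfaces} and \ref{operators}.

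Convergence of individual blocks would not be enough for this. One has to integrate over the momenta, and for large momenta the structure constants and the blocks each vary like the exponential of a quadratic function. These factors must be balanced on every pair of pants, however thin. We do not compute them. Instead we embed the theory at $c$ into the theory at one fixed $c_0>25$, tensored with three massless free fields with complex charges. The free amplitudes are Gaussian and easily bounded. The real work is to show that the embedding grows subexponentially in the level and only polynomially in the momentum. This is done in section \ref{free}, which is elementary. Apart from classical facts our only input is theorem \ref{input}, which we take from \cite{GKRV21}.

\section{Preliminaries}

\subsection{surfaces}\label{surf}

A \emph{surface} $\Si$ is a compact Riemann surface, possibly with boundary, whose components all have negative Euler characteristic. Each boundary circle comes with an analytic parametrization $\psi_j$, which maps a collar $1\le|w|<1+\ep$ biholomorphically onto a neighborhood of the circle. To \emph{sew} circle $j$ to circle $l$ we identify $\psi_j(w)$ with $\psi_l(1/w)$ for $|w|=1$. The conjugate surface $\bar\Si$ has the opposite complex structure and the parametrizations $\psi_j(\bar w)$.

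A conformal metric $\ga$ is \emph{admissible} if $\psi_j^*\ga=|w|^{-2}|dw|^2$ near each boundary circle. For two admissible metrics $\ga$ and $e^{\omega}\ga$ the anomaly is
\begin{equation}
S(\ga,e^\omega\ga)=\frac1{96\pi}\int\left(|d\omega|_\ga^2+2R_\ga\,\omega\right)d\mu_\ga
\end{equation}
where $R_\ga$ is the scalar curvature. It satisfies $S(\ga,\ga'')=S(\ga,\ga')+S(\ga',\ga'')$.

Filling in the three holes of a pair of pants $\Pi$ gives the sphere $\bbC_\infty$. The $\psi_j$ then become univalent maps on a neighborhood of the closed unit disc, and the three images of the closed disc are disjoint. We take them in $\bbC$ and put $z_j=\psi_j(0)$. The number
\begin{equation}
r_1=\frac{|\psi_1'(0)|\,|z_2-z_3|}{|z_1-z_2|\,|z_1-z_3|}
\end{equation}
and its cyclic permutations $r_2,r_3$ are M\"obius invariant. For $R>1$ close to $1$ the maps $\psi_j(Rw)$ define a smaller pair of pants $\Pi_R$, with $r_j(\Pi_R)=Rr_j(\Pi)$.

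As in \cite{Dim07} we fix a standard rotation invariant metric on the unit disc, equal to $|dw|^2$ near the center and to $|w|^{-2}|dw|^2$ near the boundary. Using it in the holes, an admissible metric $\ga$ on $\Pi$ extends to a metric $\hat\ga$ on the sphere. We set $s(\Pi,\ga)=S(\ga_{\rm round},\hat\ga)$.

\subsection{Fock modules}

Consider $d$ oscillators $a_n=(a_n^1,\dots,a_n^d)$, $n\ne0$, with $[a_m^\mu,a_n^\nu]=m\,\de^{\mu\nu}\de_{m+n,0}$ and $a_n^*=a_{-n}$. They act on the algebraic Fock space built on a unit vector $\Om$, where $a_n\Om=0$ for $n>0$. Inner products are antilinear on the left. The \emph{level} is $\cN=\sum_{n>0}a_{-n}\cdot a_n$, and on a tensor product $\cN$ means the total level. If $\eta$ has level $k$ and $n>0$, then
\begin{equation}\label{number}
\sum_{m>0,\ \mu}\|a^\mu_m\eta\|^2=k\|\eta\|^2\qquad\qquad\|a^\mu_{-n}\eta\|^2\le(k+n)\|\eta\|^2
\end{equation}

For $\la,p\in\bbC^d$, with the dot product taken bilinear, define
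\begin{equation}\label{vir}
L_n=\frac12\sum_{k\ne0,n}a_k\cdot a_{n-k}+(p+in\la)\cdot a_n\quad(n\ne0)\qquad\quad L_0=\cN+h
\end{equation}
where $h=\frac12(p\cdot p+\la\cdot\la)$. This is a representation $F(\la,p)$ of the Virasoro algebra, with central charge $d+12\la\cdot\la$ and lowest weight $h$. A tensor product of such modules is another one. We always use the Fock norm, although it is invariant only for real parameters. The adjoint of $L_n$ is the operator $L_{-n}$ of $F(\bar\la,\bar p)$. Direct computation gives
\begin{align}
L_n^*-L_{-n}&=-2(i\IM p+n\IM\la)\cdot a_{-n}&&(n\neq0)\label{adj}\\
[L_n,L_n^*]&=2n\cN+\frac d{12}(n^3-n)+n|p+in\la|^2&&(n>0)\label{comm}
\end{align}

\subsection{invariant forms}

Let $\Pi$ be a pair of pants and let $M_1,M_2,M_3$ be Verma or Fock modules with the same central charge $c$. For a rational vector field $v$ on $\bbC_\infty$ with poles only at the $z_j$, write $\psi_j^*v=v_j(w)\pa_w$ and $v_j(w)=\sum_nv_{jn}w^{n+1}$. A linear form $T$ on $M_1\otimes M_2\otimes M_3$ is \emph{$\Pi$-invariant} if for all such $v$ it satisfies the Ward identity
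\begin{equation}\label{ward}
T\circ\sum_{j,n}v_{jn}L_n^{(j)}=\frac c{12}\sum_j\operatorname{Res}_{w=0}\big(v_j\,\cS\psi_j\big)\ T
\end{equation}
Here $\cS$ is the Schwarzian derivative. Invariance is preserved by pulling back along intertwiners. Since (\ref{ward}) is linear in $(L_n,c)$, the product of two invariant forms is invariant for the tensor products of the modules.

On three Verma modules there is exactly one invariant form $T_\Pi$ with $T_\Pi(\Om\otimes\Om\otimes\Om)=1$. Its values on monomials in the $L_{-n}$ are polynomials in $c$ and the weights. These facts are standard \cite{Tes01}, \cite{FBZ04}. Rescaling $w$ in (\ref{ward}) shows that
\begin{equation}\label{scale}
T_\Pi=T_{\Pi_R}\,R^{-\cN}
\end{equation}
For a form on Fock modules, $\|T\|\in[0,\infty]$ denotes its norm as a functional on the Hilbert tensor product.

\section{Free fields}\label{free}

\subsection{amplitudes}

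We begin with the massless field with a background charge and three exponential insertions. The following estimate is folklore. It is a chiral form of the bound that was missing in \cite{Dim07}.

\begin{lem}\label{gauss}
Let $\la,p_1,p_2,p_3\in\bbC^d$ satisfy $p_1+p_2+p_3=i\la$. Then $\otimes_jF(\la,p_j)$ has a $\Pi$-invariant form $T^0_\Pi$ equal to $1$ on $\Om\otimes\Om\otimes\Om$. Its norm is bounded when the parameters stay in a bounded set.
\end{lem}

\pr By taking products we may assume $d=1$. Put $\rho=-i\la$ and $\al_j=p_j+\rho$, so that $\sum_j\al_j=2\rho$. On the $j$th module set $a_0=\al_j$ and $J(w)=\sum a_nw^{-n-1}$. Then $\sum L_nw^{-n-2}=\frac12:\!J^2\!:+\rho J'$, and $c=1-12\rho^2$. Define coefficients by
\begin{align}
\psi_j'(w)\sum_l\frac{\al_l}{\psi_j(w)-z_l}-\rho\frac{\psi_j''(w)}{\psi_j'(w)}&=\frac{\al_j}w+\sum_{n>0}m_{jn}w^{n-1}\\
\frac{\psi_j'(w)\psi_l'(w')}{(\psi_j(w)-\psi_l(w'))^2}-\frac{\de_{jl}}{(w-w')^2}&=\sum_{n,k>0}G_{jn,lk}\,w^{n-1}w'^{k-1}\label{grunsky}
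\end{align}
and let
\begin{equation}
T^0_\Pi(\xi)=\Big(\Om,\ \exp\Big(\sum\frac{m_{jn}}na_n^{(j)}+\frac12\sum\frac{G_{jn,lk}}{nk}a_n^{(j)}a_k^{(l)}\Big)\xi\Big)
\end{equation}
Under $T_\Pi^0$ a creation operator $a^{(j)}_{-n}$ can be replaced by $m_{jn}+\sum G_{jn,lk}a_k^{(l)}/k$. So the current on the $j$th module can be replaced by $\psi_j'\,\varphi(\psi_j)-\rho\psi_j''/\psi_j'$, where
\begin{equation}
\varphi(z)=\sum_l\frac{\al_l}{z-z_l}+\sum_{l}\sum_{k>0}\frac{a_k^{(l)}}k\,[w^{k-1}]\,\frac{\psi_l'(w)}{(z-\psi_l(w))^2}
\end{equation}
and $[w^{k-1}]$ extracts a Taylor coefficient. On any vector $\varphi$ is rational in $z$, and it does not depend on $j$. In $:\!J^2\!:$ there is also a contraction, given by (\ref{grunsky}) at $j=l$, $w=w'$, and this equals $\cS\psi_j/6$. Thus the Virasoro field is replaced by
\begin{equation}
(\psi_j')^2\,t(\psi_j)+\frac c{12}\cS\psi_j\qquad\qquad t=\tfrac12\varphi^2+\rho\varphi'
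\end{equation}
At infinity $\varphi=2\rho/z+\cO(z^{-2})$, and so $t=\cO(z^{-4})$. The residue theorem for $v\,t\,dz$ now gives (\ref{ward}).

The matrix $g=(G_{jn,lk}/\sqrt{nk})$ has norm at most one. This is the Grunsky inequality for disjoint discs \cite{Pom75}: up to sign $g$ is a matrix of the Beurling transform, a unitary operator on $L^2(\bbC)$, between two orthonormal families. The same holds for $\Pi_R$, whose entries are larger by $R^{n+k}$. Hence $g$ is Hilbert--Schmidt and $\|g\|<1$. The vector $\hat m=(m_{jn}/\sqrt n)$ is square summable and linear in the parameters. The usual formula for the norm of a Gaussian vector gives
\begin{equation}
\|T_\Pi^0\|^2\le\det(1-g^*g)^{-1/2}\exp\big(\|\hat m\|^2/(1-\|g\|)\big)
\end{equation}
which is the required bound. \qd

\begin{lem}\label{choose}
Given $c',h'_1,h'_2,h'_3\in\bbC$ there are $\la,p_1,p_2,p_3\in\bbC^3$ with $\sum p_j=i\la$ such that $F(\la,p_j)$ has central charge $c'$ and lowest weight $h'_j$. They can be kept bounded when $c'$ and the $h'_j$ are bounded.
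\end{lem}

\pr Let $\ell=(c'-3)/12$. Take the symmetric $3\times3$ matrix $\Gamma$ with $\Gamma_{jj}=2h'_j-\ell$, with $\Gamma_{13}=\Gamma_{23}=0$, and with $\Gamma_{12}$ chosen so that all entries sum to $-\ell$. By Takagi's factorization $\Gamma_{jl}=p_j\cdot p_l$ for some vectors with $|p_j|^2\le\|\Gamma\|$. Then $\la=-i\sum p_j$ has $\la\cdot\la=\ell$. \qd

\subsection{singular vectors}

In this subsection $d=1$. For $B\ge1$ let
\begin{equation}
U_B=\big\{(\la,p)\in\bbC^2:\ |\la|\le B,\ \ |\RE\la|\ge B^{-1},\ \ |\IM p|\le\tfrac12|\RE\la|\big\}
\end{equation}
There is no restriction on $\RE p$. By Kac's determinant formula these modules have no singular vectors of positive level. We need to know that they do not even have approximate ones.

\begin{lem}\label{coercive}
If $(\la,p)\in U_B$ then for all $\xi\in F(\la,p)$
\begin{equation}\label{h1}
\sum_{n>0}n^2\|a_n\xi\|^2\le4B^2\sum_{n>0}\|L_n\xi\|^2
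\end{equation}
The module $F(\la,p)$ is an irreducible Verma module.
\end{lem}

\re The operator $\sum a_{-n}L_n$ is familiar from the Calogero--Sutherland model \cite{AMOS95}. We insert a weight $n$, which makes the cubic part symmetric.
\bigskip

\pr For $n>0$ we have
\begin{equation}\label{Ln}
L_n=\sum_{k>0}a_{-k}a_{n+k}+\frac12\sum_{0<k<n}a_ka_{n-k}+(p+in\la)a_n
\end{equation}
Put $Z=\frac12\sum_{n,k>0}(n+k)a_{-n}a_{-k}a_{n+k}$. Symmetrizing in $n,k$ gives
\begin{equation}
\sum_{n>0}n\,a_{-n}L_n=Z+Z^*+\sum_{n>0}(np+in^2\la)a_{-n}a_n
\end{equation}
Therefore
\begin{equation}
\IM\sum_{n>0}n\,(a_n\xi,L_n\xi)=\sum_{n>0}(n\IM p+n^2\RE\la)\|a_n\xi\|^2
\end{equation}
The right side has modulus at least $(2B)^{-1}\sum n^2\|a_n\xi\|^2$. The Schwarz inequality on the left yields (\ref{h1}).

In particular no vector of positive level is singular, either in $F(\la,p)$ or in $F(\bar\la,\bar p)$. A vector of lowest level orthogonal to the submodule generated by $\Om$ would be singular in the second module. So $\Om$ is cyclic, the first module is irreducible, and a count of dimensions shows that it is a Verma module. \qd

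At level $N$ the lemma gives $\sum\|L_n\xi\|^2\ge N\|\xi\|^2/4B^2$. The next lemma replaces the constant by an arbitrarily large one and also gains a factor $|p|^2$.

\begin{lem}\label{gap}
Given $B$ and $K$ there is an $N_0$ such that for $(\la,p)\in U_B$ and $\xi$ of level $N\ge N_0$
\begin{equation}
\sum_{n>0}\|L_n\xi\|^2\ge K(N+|p|^2)\|\xi\|^2
\end{equation}
\end{lem}

\re Classically the $L_n$ are the Fourier coefficients of $\frac12u^2-\la u'$ for a real field $u$ on the circle. When $u$ is large and the $L_n$ with $n\ne0$ are small, $u^2$ is nearly constant. The bound (\ref{h1}) keeps $u$ from jumping between the two square roots. We make this precise with a semiclassical measure, a device used for Bose systems for example in \cite{AN08}.
\bigskip

\pr If not, there is a sequence of data $(\la,p,N,\xi)$ with $\|\xi\|=1$, $N\to\infty$ and
\begin{equation}\label{contra}
\sum_{n>0}\|L_n\xi\|^2\le KE\qquad\quad\sum_{n>0}n^2\|a_n\xi\|^2\le CE\qquad\quad E=N+|p|^2
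\end{equation}
The second bound is (\ref{h1}). All limits below are along this sequence. Passing to a subsequence we may assume $N/E\to\nu$ and $p/\sqrt E\to\hat p$. Since $\IM p$ is bounded, $\hat p$ is real.

We first show that $\nu=0$. Let $A_n=a_n/\sqrt E$ for $n>0$. By (\ref{number}), $A_n$ and $A_n^*$ have norm at most $1+o(1)$ on vectors of level $N+\cO(1)$. Their commutators tend to zero. Along a further subsequence $(\xi,f(A,A^*)\xi)$ converges for every polynomial $f$, and the limit does not depend on the ordering. The limit is a positive functional on a commutative algebra, and each $A_n$ is a contraction in its GNS representation. By the spectral theorem it is given by a probability measure $m$ on the sequences $(A_n)$ with $|A_n|\le1$. From (\ref{contra}) we have $\sum_{n>k}\|a_n\xi\|^2\le CE/k^2$, and hence
\begin{equation}\label{moments}
\int\sum_{n>0}n^2|A_n|^2\,dm\le C\qquad\qquad\int\sum_{n>0}|A_n|^2\,dm=\nu
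\end{equation}

Fix $n>0$ and a polynomial $f$, and let $\eta=f(A,A^*)\xi$. By (\ref{contra}), $E^{-1}(\eta,L_n\xi)\to0$. Now insert (\ref{Ln}). The term with $\la$ is $\cO(E^{-1/2})$. The terms of the first sum with $k>k_0$ contribute at most
\begin{equation}
E^{-1}\Big(\sum_{k>0}\|a_k\eta\|^2\Big)^{1/2}\Big(\sum_{k>k_0}\|a_{n+k}\xi\|^2\Big)^{1/2}\le C_f/k_0
\end{equation}
Taking the limit and then letting $k_0\to\infty$, we find $\int\bar f\,t_n\,dm=0$, where
\begin{equation}
t_n=\sum_{k>0}\bar A_kA_{n+k}+\frac12\sum_{0<k<n}A_kA_{n-k}+\hat pA_n
\end{equation}
This series converges in $L^1(m)$. Polynomials are dense in the continuous functions, so $t_n=0$ almost surely. But $t_n$ is the coefficient of $e^{-in\theta}$ in $\frac12u^2$, where
\begin{equation}
u(\theta)=\hat p+\sum_{k>0}\big(A_ke^{-ik\theta}+\bar A_ke^{ik\theta}\big)
\end{equation}
By (\ref{moments}) the real function $u$ is almost surely in $H^1$, and hence continuous. Its square is constant, so $u$ is constant. Thus all $A_k$ vanish and $\nu=0$.

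We now have $N/|p|^2\to0$, and we may assume $E\le2|p|^2$. From (\ref{Ln}),
\begin{equation}\label{second}
\sum_{n>0}(a_n\xi,L_n\xi)=pN+i\la\sum_{n>0}n\|a_n\xi\|^2+W+\tfrac12\overline W\qquad\quad W=\sum_{n,k>0}(a_ka_n\xi,a_{n+k}\xi)
\end{equation}
By (\ref{contra}) and the Schwarz inequality, the left side and the term with $\la$ are both $\cO(|p|\sqrt N)$. The Schwarz inequality in $k$ gives $|W|\le N\sum_n\|a_n\xi\|$. Splitting the last sum at $k_0$ we get
\begin{equation}
|W|\le N\big(\sqrt{k_0N}+C|p|/\sqrt{k_0}\big)
\end{equation}
Divide (\ref{second}) by $|p|N$ and take the limit. The result is $1\le C/\sqrt{k_0}$ with $C$ independent of $k_0$, which is absurd. \qd

\subsection{intertwiners}

The next lemma is the central estimate. It compares the Fock norms in two free field realizations of the same Verma module.

\begin{lem}\label{key}
Let $(\la,p)\in U_B$. Let $F(\la',p')$ be a Fock module with $d\le4$, $|\la'|\le B$ and $|\IM p'|\le B$, having the same central charge and lowest weight as $F(\la,p)$. Let
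\[X:F(\la,p)\to F(\la',p')\]
be the intertwiner with $X\Om=\Om$, and let $X_N$ be its restriction to level $N$. For every $\ep>0$ there are $C,m$, depending only on $B$ and $\ep$, such that
\begin{equation}
\|X_N\|_{HS}\le C(1+|p|)^me^{\ep N}
\end{equation}
\end{lem}

\re The proof moves $L_n$ repeatedly around a trace, as in Zhu's recursion \cite{Zhu96}, but with inequalities in place of identities.
\bigskip

\pr The map $X$ exists by lemma \ref{coercive}. Its adjoint $Y$ is an intertwiner from $F(\bar\la',\bar p')$ to $F(\bar\la,\bar p)$, and from now on $L_n$ refers to these two modules. Operator norms in this proof are Hilbert--Schmidt norms. Let $y_k=\|Y_k\|$. Then $y_0=1$, and we put $y_k=0$ for $k<0$.

Equality of the weights gives $|p'|^2=\RE(p'\cdot p')+2|\IM p'|^2\le|p|^2+C$. Fix $N\ge1$ and put $E=N+|p|^2$. Let $\eta$ be a vector of level at most $N$ in either module, and let $n>0$. By (\ref{number}), (\ref{adj}) and (\ref{comm}),
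\begin{equation}
\|L_{-n}\eta\|\le\|L_n\eta\|+\beta\|\eta\|\qquad\qquad\|L_n^*\eta\|\le\|L_{-n}^*\eta\|+\beta\|\eta\|
\end{equation}
with $\beta=Cn^{3/2}\sqrt E$ and $C$ depending only on $B$. So for $k\le N$
\begin{equation}
\begin{split}
\|L_nY_k\|=\|Y_{k-n}L_n\|&=\|L_n^*Y_{k-n}^*\|\\
&\le\|L_{-n}^*Y_{k-n}^*\|+\beta y_{k-n}\\
&=\|L_{-n}Y_{k-2n}\|+\beta y_{k-n}\\
&\le\|L_nY_{k-2n}\|+\beta(y_{k-n}+y_{k-2n})
\end{split}
\end{equation}
In the third line we took the adjoint again and used $Y_{k-n}L_{-n}=L_{-n}Y_{k-2n}$. Iteration gives
\begin{equation}\label{kms}
\|L_nY_N\|\le Cn^{3/2}\sqrt E\ \sum_{j\ge1}y_{N-jn}
\end{equation}

Call $N\ge1$ a \emph{record} if $e^{-\ep k}y_k\le e^{-\ep N}y_N$ for all $k<N$. At a record $y_N>0$, and (\ref{kms}) implies
\begin{equation}
\sum_{n>0}\|L_nY_N\|^2\le K_\ep E\,y_N^2\qquad\qquad K_\ep=C^2\sum_{n>0}\frac{n^3}{(e^{\ep n}-1)^2}
\end{equation}
Now use lemma \ref{gap} with $K=K_\ep+1$, applied to $Y_Ne$ and summed over an orthonormal basis of vectors $e$. It shows that every record is less than $N_0$. Consequently
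\begin{equation}
y_N\le e^{\ep N}\max_{k<N_0}y_k
\end{equation}
for all $N$. For $1\le N<N_0$, (\ref{h1}) and (\ref{kms}) give $y_N\le C(1+|p|)\max_{k<N}y_k$. The lemma follows with $m=N_0$. \qd

\section{Liouville fields}

\subsection{a standard Hilbert space}

For $\RE Q>0$ and $|\IM P|\le\frac14\RE Q$ put
\begin{equation}
V_{Q,P}=F(Q/\sqrt2,\sqrt2P)\qquad\quad c=1+6Q^2\qquad\quad h=Q^2/4+P^2
\end{equation}
By lemma \ref{coercive} this is the Verma module with central charge $c$ and weight $h$. The passage from monomials in the $L_{-n}$ to the Fock basis is polynomial in $(Q,P)$ and invertible at each level. So the values of $T_\Pi$ on Fock basis vectors are holomorphic in $Q$ and the momenta.

Let $\cF$ be the completed Fock space of one oscillator, and define
\begin{equation}
\cK=\cF\otimes\cF\qquad\qquad\cH=L^2(\bbR_+,dP;\cK)
\end{equation}
The fiber at $P$ is the completion of $V_{Q,P}\otimes V_{Q,P}$. The space $\cH$ does not depend on $Q$, but the two Virasoro actions on it do. They are unitary when $Q$ is real.

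The Shapovalov form on $V_{Q,P}$ is the symmetric bilinear form with $L_n^t=L_{-n}$ which equals $1$ on $(\Om,\Om)$. Let $\Xi_k(P)\in\cF\otimes\cF$ be the inverse tensor at level $k$. The bilinear Fock form with $a_n^t=a_{-n}$ pairs $F(\la,p)$ invariantly with $F(-\la,p)$. Hence $\Xi_k=\sum_eXe\otimes e$, where $X:F(-\la,p)\to F(\la,p)$ is the intertwiner and $e$ runs over the normalized monomials in the $a_{-n}$ of level $k$. Lemma \ref{key} gives, for every $\ep>0$ and locally uniformly in $Q$,
\begin{equation}\label{xi}
\|\Xi_k(P)\|\le C(1+|P|)^me^{\ep k}
\end{equation}
For real $P$ the derivatives in $P$ obey bounds of the same form, by Cauchy's estimate. We write $\Xi(P)$ for the formal sum $\sum_{k,l}\Xi_k\otimes\Xi_l$ in $\cK\otimes\cK$. Here $\Xi_k$ joins the first factors of the two copies of $\cK$, and $\Xi_l$ joins the second factors.

\subsection{the problem}\label{problem}

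In a symmetric normalization the DOZZ constant is
\begin{equation}\label{dozz}
\cC_Q(P_1,P_2,P_3)=\frac{\prod_{j}\big(\Up(2iP_j)\Up(-2iP_j)\big)^{1/2}}{\prod_{\pm,\pm}\Up\big(\frac Q2+i(P_1\pm P_2\pm P_3)\big)}
\end{equation}
The function $\Up$ and the square root are specified in appendix \ref{A}. There we see that $\cC_Q$ is holomorphic for $\RE Q>0$, vanishes if some $P_j=0$, and is positive if $Q$ and the $P_j$ are.

The amplitude of a pair of pants with admissible metric $\ga$ is the form on $\cK^{\otimes3}$
\begin{equation}\label{Api}
A_{\Pi,\ga}(Q,P)=e^{c\,s(\Pi,\ga)}\ \cC_Q(P)\ \prod_jr_j^{2h_j}\ \ T_\Pi\otimes T_{\bar\Pi}
\end{equation}
Here $P=(P_1,P_2,P_3)$ and $h_j=Q^2/4+P_j^2$. The form $T_\Pi$ acts on the first factors $V_{Q,P_j}$ and $T_{\bar\Pi}$ acts on the second.

Now let $\Si$ be any surface, with admissible metric $\ga$ and $n\ge0$ boundary circles. Cut it into pairs of pants along analytically parametrized curves, and choose a conformal metric $\ga'$ which is admissible on each piece. Give momenta $P=(P_1,\dots,P_n)$ to the boundary circles and a momentum $P_e$ to each cut $e$. The proposed amplitude is the form on $\cK^{\otimes n}$
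\begin{equation}\label{Asi}
A_{\Si,\ga}(Q,P)(\xi)=e^{c\,S(\ga',\ga)}\int_{P_e>0}\Big(\bigotimes_\Pi A_{\Pi,\ga'}\Big)\Big(\xi\otimes\bigotimes_e\Xi(P_e)\Big)\prod_edP_e
\end{equation}
where $\Xi(P_e)$ occupies the two slots on either side of $e$. Four things have to be shown.
\begin{enumerate}
\item The sums over levels and the integrals in (\ref{Asi}) converge.
\item The result does not depend on the cuts or on $\ga'$.
\item It defines trace class operators between tensor powers of $\cH$.
\item Sewing corresponds to composition, and for $c>1$ conjugation of surfaces corresponds to the adjoint.
\end{enumerate}

We will use the following known result for $c>25$.

\begin{thm}[Guillarmou, Kupiainen, Rhodes, Vargas]\label{input}
Let $Q>2$.
\begin{enumerate}
\item For every pair of pants, $\int_{\bbR_+^3}\|A_{\Pi,\ga}(Q,P)\|^2\,dP<\infty$.
\item For every surface, two choices of the cuts and of $\ga'$ give the same value in (\ref{Asi}) for almost every $P$.
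\end{enumerate}
\end{thm}

\re The translation from \cite{GKRV21} is as follows. There the amplitudes are defined by the functional integral, without any cutting. They are Hilbert--Schmidt and Weyl covariant, and they satisfy the gluing rule (Propositions 5.1 and 5.2). Their state space is a direct integral of the modules $V_{Q,P}\otimes V_{Q,P}$ with respect to Lebesgue measure (Proposition 6.3, from \cite{GKRV24}; their momentum is $2P$). In this representation the amplitude of a pair of pants is the three point function on the filled sphere, multiplied by the holomorphic and antiholomorphic solutions of the Ward identities (Theorem 1.5; see also \cite[Theorem 1.1]{BGKRX26}). By the DOZZ formula \cite{KRV20} this is (\ref{Api}), up to a constant and a phase on each leg. The phases cancel across a cut. The constants combine into a factor depending only on $Q$, the cosmological constant and the topology of $\Si$.

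\subsection{amplitudes}

Let $A(Q,P)$ be a form on $\cK^{\otimes n}$, defined for $\RE Q>0$ and $P\in[0,\infty)^n$. We call it \emph{regular} if it is holomorphic in $Q$, is smooth in $P$, vanishes whenever some $P_j=0$, and obeys the following bounds. For each compact set $\cQ$ in the right half plane there are $\de>0$ and constants $C_\al$ such that
\begin{equation}\label{regular}
\|\pa_P^\al A(Q,P)\,e^{\de\cN}\|\le C_\al\,e^{-\de|P|^2}\qquad\quad Q\in\cQ
\end{equation}

\begin{thm}\label{pants}
The amplitude of every pair of pants is regular.
\end{thm}

\pr Fix $\cQ$. Fix also $Q_0=3$, with central charge $c_0=55$. Choose $R>1$ so that $\Pi_R$ is defined, give $\Pi_R$ any admissible metric, and let $\de=\frac12\log R$. For $P^0\in[0,\infty)^3$ let $\eta=\ka(1+|P^0|)^{-2}$, where $\ka\in(0,1]$ is small depending on $\cQ$. We compare complex momenta $P$ with real momenta $P'$ such that
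\begin{equation}\label{box}
|P_j-P_j^0|\le\eta\qquad\qquad P_j^0<P_j'\le P_j^0+\eta
\end{equation}
The constants $C,m$ below may change from line to line. They do not depend on $Q\in\cQ$ or on $P^0,P,P'$.

Let $h_j$ be the weight of $V_{Q,P_j}$ and $h^0_j$ the weight of $V_{Q_0,P_j'}$. By the choice of $\eta$ the differences $h_j-h^0_j$ are bounded, and so is $c-c_0$. Lemma \ref{choose} supplies Fock modules $M_j$ with bounded parameters, central charge $c-c_0$ and lowest weights $h_j-h^0_j$. By lemma \ref{gauss} they carry an invariant form $T^0_{\Pi_R}$ of bounded norm. Now consider the intertwiners
\begin{equation}
X_j:V_{Q,P_j}\to V_{Q_0,P_j'}\otimes M_j
\end{equation}
The target is a Fock module with $d=4$. Its parameters are bounded, except for the real momentum $\sqrt2P_j'$. So lemma \ref{key} applies, with $B$ depending only on $\cQ$. Taking $\ep=\de$ we obtain the operator norm bound
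\begin{equation}
\|X_jR^{-\cN}e^{\de\cN}\|\le C(1+|P^0|)^m
\end{equation}
The uniqueness of invariant forms on Verma modules, together with (\ref{scale}), gives
\begin{equation}\label{factor}
T_\Pi^{Q,P}=\big(T_{\Pi_R}^{Q_0,P'}\otimes T^0_{\Pi_R}\big)\circ(X_1\otimes X_2\otimes X_3)\,R^{-\cN}
\end{equation}
Therefore
\begin{equation}
\|T_\Pi^{Q,P}e^{\de\cN}\|\le C(1+|P^0|)^m\,\|T_{\Pi_R}^{Q_0,P'}\|
\end{equation}
The same argument applies to $\bar\Pi$.

Next we compare the scalar factors in (\ref{Api}). Since $r_j(\Pi_R)=Rr_j(\Pi)$,
\begin{equation}
\prod_j|r_j(\Pi)^{2h_j}|\le C\,R^{-2|P^0|^2}\prod_jr_j(\Pi_R)^{2h^0_j}
\end{equation}
By lemma \ref{ups} in the appendix,
\begin{equation}\label{ratio}
P_1'P_2'P_3'\ |\cC_Q(P)|\le C(1+|P^0|)^m\,\cC_{Q_0}(P')
\end{equation}
Multiplying these estimates, we have
\begin{equation}
P_1'P_2'P_3'\ \|A_{\Pi}(Q,P)e^{\de\cN}\|\le C(1+|P^0|)^mR^{-2|P^0|^2}\,\|A_{\Pi_R}(Q_0,P')\|
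\end{equation}
Square this and integrate over $P'$ in the box (\ref{box}). The integral of $(P_1'P_2'P_3')^2$ is at least $(\eta^3/3)^3$. The integral of $\|A_{\Pi_R}(Q_0,P')\|^2$ is bounded by the first part of theorem \ref{input}. Hence
\begin{equation}
\|A_\Pi(Q,P)e^{\de\cN}\|\le C(1+|P^0|)^mR^{-2|P^0|^2}
\end{equation}
on the whole polydisc $|P_j-P^0_j|\le\eta$.

The values of $A_\Pi$ on basis vectors are holomorphic in $(Q,P)$, so this bound makes $A_\Pi e^{\de\cN}$ holomorphic in norm. In Cauchy's estimate at $P^0$ each derivative costs a factor $\eta^{-1}$. All these polynomial factors are absorbed by the Gaussian, and (\ref{regular}) follows. The vanishing at $P_j=0$ comes from $\cC_Q$. \qd

\subsection{sewing}

\begin{thm}\label{surfaces}
Let $\Si$ be any surface and $\RE Q>0$.
\begin{enumerate}
\item The expression (\ref{Asi}) converges absolutely and $A_{\Si,\ga}$ is regular.
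\item It does not depend on the cuts or on $\ga'$. For admissible metrics $\ga_1,\ga_2$ we have $A_{\Si,\ga_2}=e^{cS(\ga_1,\ga_2)}A_{\Si,\ga_1}$.
\item If $\Si$ is obtained by sewing two boundary circles of a surface $\Si'$, connected or not, then
\begin{equation}\label{sew}
A_{\Si,\ga}(Q,P)(\xi)=\int_0^\infty A_{\Si',\ga}(Q,P,P_e,P_e)\big(\xi\otimes\Xi(P_e)\big)\,dP_e
\end{equation}
\end{enumerate}
\end{thm}

\pr Let $Q$ range over a compact set, and take a $\de$ which serves in theorem \ref{pants} for all the pieces. Consider the term of the integrand in (\ref{Asi}) with levels $(k_e,l_e)$ on the cuts. Composed with $e^{\de\cN}$ on the boundary slots, it has norm at most
\begin{equation}
\prod_\Pi\|A_{\Pi,\ga'}\,e^{\de\cN}\|\ \prod_ee^{-2\de(k_e+l_e)}\|\Xi_{k_e}(P_e)\|\,\|\Xi_{l_e}(P_e)\|
\end{equation}
This is the Schwarz inequality in the tensor product of all the slots, so it includes the case where a piece is sewn to itself. By (\ref{xi}) the second product, summed over the levels, is bounded by a polynomial in the $P_e$. By theorem \ref{pants} the first product is bounded by a Gaussian in all the momenta. The same holds after differentiating in the boundary momenta. Dominated convergence proves the first point.

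Take two choices of cuts and metric. For $Q>2$ the two amplitudes agree for almost every $P$ by theorem \ref{input}, and so for every $P$ by continuity. For fixed $P$ both are holomorphic in the right half plane. Hence they agree there. The dependence on the metric follows from the cocycle identity for $S$.

For the third point, cut $\Si'$ into pairs of pants. Adding the sewn circle to the cuts gives a decomposition of $\Si$, which we are now free to use in (\ref{Asi}). Then (\ref{sew}) is Fubini's theorem. \qd

To obtain operators, divide the boundary circles into a set $I$ of in-circles and a set $I'$ of out-circles. Contract each out-slot $j$ of $A_{\Si,\ga}(Q,P)$ with one side of $\Xi(P_j)$. The result is a kernel whose values are maps from $\cK^{\otimes I}$ to $\cK^{\otimes I'}$. Integration over the incoming momenta defines
\begin{equation}
A^{I'I}_{\Si,\ga}:\ \cH^{\otimes I}\to\cH^{\otimes I'}
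\end{equation}
By theorem \ref{surfaces} this depends only on the isomorphism class of the parametrized surface with its metric, and it is Weyl covariant. Disjoint unions go to tensor products.

\begin{thm}\label{operators}
Let $c\in\bbC\setminus(-\infty,1]$.
\begin{enumerate}
\item Each $A^{I'I}_{\Si,\ga}$ is trace class and is a holomorphic function of $c$.
\item Let $\Si$ be made by sewing the out-circles $I'$ of $\Si_1$ to the in-circles of $\Si_2$, and let $\ga$ be the union of the metrics $\ga_1,\ga_2$. Then
\begin{equation}
A^{I''I}_{\Si,\ga}=A^{I''I'}_{\Si_2,\ga_2}\ A^{I'I}_{\Si_1,\ga_1}
\end{equation}
\item If $c>1$ then $\big(A^{I'I}_{\Si,\ga}\big)^*=A^{II'}_{\bar\Si,\ga}$.
\end{enumerate}
\end{thm}

\pr The map $Q\mapsto1+6Q^2$ is a biholomorphism from the right half plane onto the given region. Use (\ref{xi}) and its derivatives with $\ep<\de$. They show that the kernel again satisfies (\ref{regular}), in Hilbert--Schmidt norm and with a smaller $\de$. It still vanishes when some $P_j=0$.

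Let $D=-d^2/dP^2+P^2$ on $\bbR_+$ with the Dirichlet condition. Its eigenvalues are $4k+3$, so $G=D^{-1}\otimes e^{-\de\cN}$ is Hilbert--Schmidt on $\cH$. The properties just listed allow us to apply $G^{-1}$ in every outgoing variable, and the kernel stays square integrable. Thus $A^{I'I}=G^{\otimes I'}A'$ with $A'$ Hilbert--Schmidt and locally bounded in $Q$. This proves the first point. (If $I'$ is empty the operator has rank at most one.)

The second point follows by applying (\ref{sew}) to one circle at a time.

For the third point let $Q>0$. On $V_{Q,P}$ let $\Theta$ be the antilinear involution which fixes $\Om$ and commutes with the $L_n$. Since $L_n^*=L_{-n}$, the inner product $(\xi',\xi)$ is the Shapovalov pairing of $\Theta\xi'$ with $\xi$. Extend $\Theta$ to tensor products. Conjugating (\ref{ward}) gives $T_{\bar\Pi}(\Theta\xi)=\overline{T_\Pi(\xi)}$. The scalar factors in (\ref{Api}) are real and are the same for $\Pi$ and $\bar\Pi$, and $\Theta$ fixes each $\Xi_k$. It follows that $A_{\bar\Si}(\Theta\xi)=\overline{A_\Si(\xi)}$. Now take $\xi\in\cK^{\otimes I}$ and $\xi'\in\cK^{\otimes I'}$. At each value of the momenta the kernels satisfy
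\begin{equation}
(\xi',A^{I'I}_\Si\xi)=A_\Si(\Theta\xi'\otimes\xi)=\overline{A_{\bar\Si}(\xi'\otimes\Theta\xi)}=\overline{(\xi,A^{II'}_{\bar\Si}\xi')}
\end{equation}
which is the assertion. \qd

\res
\begin{enumerate}
\item Evaluating (\ref{Asi}) on the vectors $\Om\otimes\Om$ gives the bootstrap integral for a correlation function of $n$ exponential fields with real momenta in genus $g$, where $2g-2+n>0$. By theorem \ref{surfaces} all these integrals converge and have the same value in every channel. Crossing symmetry and modular covariance are the cases $(g,n)=(0,4)$ and $(1,1)$.

\item Theorem \ref{pants} adds something even for $c>25$. The blocks of \cite{GKRV21}, \cite{BGKRX26} are defined for almost every momentum, and here there is a bound at every momentum.

\item The restriction to negative Euler characteristic is already present in the Hilbert--Schmidt statements for $c>25$. The spectrum is continuous and there is no vacuum vector, so the disc has no amplitude in $\cH$ and annuli do not give compact operators.

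\item The half line $c\le1$ is not treated. Lemma \ref{coercive} fails there for real momenta. A theory with different structure constants is expected on it \cite{RS15}.
\end{enumerate}

\appendix
\section{the structure constants}\label{A}

Write $Q=b+b^{-1}$. If $\RE Q>0$ then $b$ and $b^{-1}$ have positive real parts. Put $\sigma=(b^{-1}-b)/2$, so that $\sigma^2=Q^2/4-1$, and let
\begin{equation}
k_Q(t)=\frac1{\sinh(bt/2)\sinh(t/2b)}=\frac2{\cosh(Qt/2)-\cosh\sigma t}
\end{equation}
For $\tau=0$ or $\tau=\sigma$ define
\begin{equation}\label{u}
u_Q(y,\tau)=\int_0^\infty\Big[(\tau^2-y^2)e^{-t}+\tfrac12k_Q(t)\big(1-\cosh\tau t\,\cos yt\big)\Big]\frac{dt}t
\end{equation}
The integral converges for $|\IM y|<\min(\RE b,\RE b^{-1})$. It is even in $\sigma$, and hence holomorphic in $Q$. It is real when $Q$ and $y$ are real.

The integral formula which defines $\Up$ \cite{ZZ96} says that
\begin{equation}
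\Up(Q/2+iy)=e^{u_Q(y,0)}\qquad\qquad\Up(b+iy)\Up(b-iy)=e^{2u_Q(y,\sigma)}
\end{equation}
The shift relation $\Up(x+b)=b^{1-2bx}\,\Gamma(bx)\Gamma(1-bx)^{-1}\Up(x)$ implies
\[\Up(iy)\Up(-iy)=y^2\,\Up(b+iy)\Up(b-iy)\]
So the precise meaning of (\ref{dozz}) is
\begin{equation}\label{Cexp}
\cC_Q(P)=8P_1P_2P_3\ \exp\Big(\sum_ju_Q(2P_j,\sigma)-\sum_{\pm,\pm}u_Q(P_1\pm P_2\pm P_3,0)\Big)
\end{equation}
The properties stated after (\ref{dozz}) can be read off from this formula.

\begin{lem}\label{ups}
Let $\cQ$ be compact in the right half plane. If $\ka$ is small enough, then (\ref{ratio}) holds for all $Q\in\cQ$ and all momenta satisfying (\ref{box}).
\end{lem}

\pr We may assume $Q_0\in\cQ$. Uniformly on $\cQ$, and for both values of $\tau$, the function $f_Q(t)=k_Q(t)\cosh\tau t$ is $4t^{-2}+\cO(1)$ for $t\le1$. For $t\ge1$ it is $\cO(e^{-at})$ with some $a>0$. The numbers $u_Q(0,\tau)$ are bounded, and
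\begin{equation}
u_Q(y,\tau)-u_Q(0,\tau)=\int_0^\infty\Big[-y^2e^{-t}+\tfrac12f_Q(t)(1-\cos yt)\Big]\frac{dt}t
\end{equation}
The singularity of $f_Q$ at zero does not depend on $Q$, so $|f_Q-f_{Q_0}|\le Ce^{-at}$ for all $t>0$. Let $\tau_0$ be the value corresponding to $\tau$ at $Q_0$. Then for real $y$
\begin{equation}\label{log}
|u_Q(y,\tau)-u_{Q_0}(y,\tau_0)|\le C+C\int_0^\infty e^{-at}\min(1,y^2t^2)\frac{dt}t\le C\log(2+|y|)
\end{equation}
Next differentiate in $y$. For $t\le1$ use the bound $|\sin z-z|\le C|z|^2$, which holds in any horizontal strip. We find
\begin{equation}\label{deriv}
|\pa_yu_Q(y,\tau)|\le C(1+|y|)^2\qquad\quad\text{for }|\IM y|\le a/2
\end{equation}

The arguments of $u$ in (\ref{Cexp}) at $P$ and at $P'$ differ by at most $6\eta$, and they have size $\cO(1+|P^0|)$. If $3\ka\le a/2$, then (\ref{deriv}) shows that replacing $P$ by $P'$ changes the exponent in (\ref{Cexp}) by a bounded amount. By (\ref{log}), replacing $Q$ by $Q_0$ then changes it by $\cO(\log(2+|P^0|))$. Since $|P_1P_2P_3|\le(1+|P^0|)^3$, this gives (\ref{ratio}). \qd

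\end{document}
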